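\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The intersection spectrum conjecture]{The intersection spectrum conjecture for quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Z$ with potential $v(\theta+j\alpha)$ and the periodic operators obtained when the irrational frequency $\alpha$ is replaced by its continued fraction approximants. Let $v$ be absolutely continuous and let $\alpha$ be arbitrary. We prove that the intersection over $\theta$ of the periodic spectra converges in measure to the essential support of the absolutely continuous spectrum. This is Last's intersection spectrum conjecture, known before for analytic and some Gevrey potentials. We also prove that the union over $\theta$ converges in measure to the spectrum. The first result fails for every modulus of continuity weaker than the Lipschitz one. For a suitable continuous $v$ there is absolutely continuous spectrum although all the intersections are empty.
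\end{abstract}

\maketitle

\section{Introduction}

Quasi-periodic Schr\"odinger operators describe electrons in incommensurate structures and in planar crystals in a magnetic field. Their spectra are usually computed by replacing the frequency with a nearby rational number. The operator then becomes periodic, but its bands depend on the phase. This dependence can be removed in two ways.

$\bullet$ One takes the \emph{union} of the spectra over all phases. It converges to the quasi-periodic spectrum in the Hausdorff metric \cite{AS83}. This does not give convergence of the Lebesgue measure, because the number of bands tends to infinity.

$\bullet$ One takes the \emph{intersection} of the spectra over all phases. Y.~Last conjectured that it converges, up to null sets, to the absolutely continuous spectrum; see \cite{JM12,Sh11}.

Both questions grew out of the work \cite{AMS90,L93} on the almost Mathieu operator. Jitomirskaya and Marx \cite{JM12} answered them for analytic potentials and asked whether analyticity is needed. Our aims are:

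\noindent 1) \emph{to prove the conjecture for all absolutely continuous potentials and all irrational frequencies;}

\noindent 2) \emph{to prove, in the same generality, that the measure of the spectrum is the limit of the measures of the periodic spectra;}

\noindent 3) \emph{to show that the first result is sharp, and that the conjecture is false for continuous potentials.}

For the second aim we use the way Korotyaev and Saburova \cite{KS17} bound the total length of the bands on a periodic graph. They enclose the variable part of the fiber operator between diagonal matrices $-B$ and $B$. All eigenvalues together then sweep a set of measure at most $2\Tr B$, however many there are. We apply this to the phase and the frequency in place of the quasimomentum. The trace of $B$ is then bounded by a multiple of $\|v'\|_{L^1}$, independently of the period. So the rough part of the potential affects only a small set of energies. Our proofs require neither complex analysis in the phase nor a KAM scheme. Trace estimates of a related kind were used for the almost Mathieu operator in \cite{AMS90,BJK}.

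\subsection{Quasi-periodic operators}
Let $\T=\R/\Z$ and let $v:\T\to\R$ be continuous. For $\alpha\in\R$ and $\theta\in\T$ define on $\ell^2(\Z)$
$$
(H_{\alpha,\theta}u)(j)=u(j+1)+u(j-1)+v(\theta+j\alpha)u(j).
$$
The transfer matrices are
$$
A(E,\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad
A^\alpha_m(E,\theta)=\prod_{0\le j<m}A(E,\theta+j\alpha).
$$
In all matrix products the index increases from right to left.

Let $\alpha$ be irrational. Then the spectrum $\Sigma$ of $H_{\alpha,\theta}$ does not depend on $\theta$. The Lyapunov exponent and its zero set are
$$
L(E)=\lim_{m\to\infty}\frac1m\int_\T\log\|A^\alpha_m(E,\theta)\|\,d\theta,\qquad
\cZ=\{E\in\R:L(E)=0\}\subset\Sigma .
$$
By the Ishii--Pastur--Kotani theorem, $\cZ$ is an essential support of the absolutely continuous spectrum for almost every $\theta$; see \cite{D07,S83}. We write $|X|$ for the Lebesgue measure of a set $X$, and $\sd$ for the symmetric difference.

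\subsection{Periodic approximants}
Let $\beta=p/q$; all fractions are irreducible. The \emph{monodromy matrix} and the \emph{discriminant} are
$$
M_\beta(E,\theta)=A_q^\beta(E,\theta),\qquad D_\beta(E,\theta)=\Tr M_\beta(E,\theta).
$$
The discriminant is invariant under $\theta\mapsto\theta+\beta$, so it is $1/q$-periodic in $\theta$.

The fiber operator $H_{\beta,\theta}(k)$, $k\in[0,\pi]$, is the $q\times q$ matrix given by the boundary condition $u(j+q)=e^{ik}u(j)$. Its eigenvalues $\lambda_1(k,\theta)\le\dots\le\lambda_q(k,\theta)$ are continuous, and $1/q$-periodic in $\theta$. They define the bands $\sigma_j(\theta)=\lambda_j([0,\pi],\theta)$, and
$$
\sigma(H_{\beta,\theta})=\bigcup_{j=1}^q\sigma_j(\theta)=\{E:|D_\beta(E,\theta)|\le2\}.
$$
We put
$$
S_-(\beta)=\bigcap_{\theta\in\T}\sigma(H_{\beta,\theta}),\qquad
S_+(\beta)=\bigcup_{\theta\in\T}\sigma(H_{\beta,\theta}).
$$
The set $S_+(\beta)$ is a union of $q$ intervals. When the potential has to be indicated, we write $H^v_{\beta,\theta}$, $D^v_\beta$, $S_-^v(\beta)$.

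The continued fraction approximants of $\alpha$ are denoted by $\beta_n=p_n/q_n$. They satisfy
\begin{equation}\label{cf}
|\alpha-\beta_n|\le q_n^{-2}.
\end{equation}

\section{Main results}

\subsection{The intersection spectrum}
Last \cite{L93} bounded the measure of the absolutely continuous spectrum from below in terms of periodic spectra. The difficult direction is the opposite one: a typical energy in $\cZ$ must lie in a band for \emph{every} phase. For analytic $v$, Shamis \cite{Sh11} obtained a weak form of this, and Jitomirskaya and Marx \cite{JM12} proved the conjecture. Cheng, Ge, You and Zhou \cite{CGYZ22} extended it to a range of Gevrey classes. Recent work treats the dependence of $S_-$ on the frequency for the almost Mathieu operator \cite{GK26}, and approximation of the capacity of spectra \cite{HJ26}.

\begin{theorem}\label{T1}
Let $v$ be absolutely continuous and let $\alpha$ be irrational. Then
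$$
\lim_{n\to\infty}|S_-(\beta_n)\sd\cZ|=0,\qquad
\lim_{n\to\infty}\,\sup_{\theta\in\T}|\sigma(H_{\beta_n,\theta})\sd\cZ|=0 .
$$
\end{theorem}

\noindent\textbf{Remarks.} 1) The convergence is in measure, along the whole sequence. By the Borel--Cantelli lemma there is a subsequence along which the sets $\liminf S_-(\beta_n)$ and $\limsup S_-(\beta_n)$ both equal $\cZ$ up to null sets. The only property of the approximants that we use is \eqref{cf}.

2) The conjecture is a statement modulo null sets, and we represent the absolutely continuous spectrum by its essential support $\cZ$. The closed set $\Sigma_{ac}$ is the essential closure of $\cZ$. It can replace $\cZ$ in the theorem if and only if $|\Sigma_{ac}\setminus\cZ|=0$. This holds whenever $L$ is continuous in $E$, for instance for analytic $v$ \cite{BJ02}. We make no claim about $\Sigma_{ac}\setminus\cZ$ in general.

3) We treat the periodic operator as a perturbation in the frame supplied by Kotani theory. This device comes from Avila and Krikorian \cite{AK06,AK15}, who used it to find the limits of renormalization of differentiable cocycles, and from Avila, Last and Simon \cite{ALS10}, who used it for shifts of the energy.

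\subsection{The Lebesgue measure of the spectrum}
For $v\in C^1$, the H\"older continuity of the spectrum proved in \cite{AMS90} gives $|S_+(\beta_n)|\to|\Sigma|$ along subsequences on which $q_{n+1}/q_n\to\infty$. It gives nothing for frequencies of bounded type, such as the golden mean. Convergence along suitable sequences of approximants was later obtained for analytic $v$ \cite{JK02,JM12}, for H\"older potentials of exponent above $1/2$ when $L$ is positive \cite{JMa14}, and for $v\in C^k$ with $k$ large \cite{Z20}. Becker, Jitomirskaya and Krasovsky \cite{BJK} proved convergence along the whole sequence for $C^1$ Jacobi matrices whose off-diagonal coefficient has a zero. That hypothesis excludes Schr\"odinger operators.

\begin{theorem}\label{T2}
Let $v$ be absolutely continuous and let $\alpha$ be irrational. Then

i) $|S_+(\beta_n)\sd\Sigma|\to0$, and in particular $|S_+(\beta_n)|\to|\Sigma|$;

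ii) the part of the spectrum where $L$ is positive satisfies $|\Sigma\setminus\cZ|\le2\|v'\|_{L^1}$.
\end{theorem}

\subsection{Potentials of lower regularity}
Lipschitz functions are absolutely continuous. No weaker modulus of continuity is sufficient in Theorem \ref{T1}.

\begin{theorem}\label{T3}
i) There are a continuous $v$ and an irrational $\alpha$ such that $|\cZ|\ge1$ and $S_-(\beta_n)=\varnothing$ for all $n\ge1$.

ii) Let $\omega:(0,\infty)\to(0,\infty)$ be non-decreasing, with $\omega(h)/h\to\infty$ as $h\to0$. There are an irrational $\alpha$ and a continuous $v$ such that $|v(\theta+h)-v(\theta)|\le\omega(h)$ for all $\theta$ and $h>0$, and
$$
|\cZ|\ge1,\qquad \liminf_{n\to\infty}|S_-(\beta_n)|=0 .
$$
\end{theorem}

\noindent\textbf{Remarks.} 1) In item i) the conjecture fails along every subsequence, with either $\cZ$ or $\Sigma_{ac}$ as the proposed limit. In item ii) one can take $v$ H\"older continuous of every exponent below $1$.

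2) The examples are built by successive slow deformations of periodic operators. For this technique see \cite{A15,FK09}.

\medskip

The paper is arranged as follows. Section \ref{S3} contains the trace estimates and three auxiliary lemmas. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S4}, and Theorem \ref{T3} in Section \ref{S5}. Section \ref{S6} lists the known results that we use; we refer to them as facts i)--v).

\section{Trace estimates and transfer matrices}\label{S3}

\subsection{Frames}
Put
$$
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad N=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
$$
Adding a number $w$ to the potential at one site replaces the matrix $A$ at that site by $A(I+wN)$.

Let $\cS$ be the space of real symmetric traceless $2\times2$ matrices. Every real traceless matrix is the sum of a multiple of $J$ and its \emph{symmetric part}, which lies in $\cS$. Non-zero elements of $\cS$ are invertible, and
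\begin{equation}\label{rot}
R^{-1}JR=J,\qquad R^{-1}SR=SR^2\qquad (R\in SO(2),\ S\in\cS).
\end{equation}

Fix an energy $E$ and a frequency $\alpha$, rational or not. A \emph{frame} is a measurable map $\Phi:\T\to SL(2,\R)$ such that almost everywhere
$$
R(\theta):=\Phi(\theta+\alpha)^{-1}A(E,\theta)\Phi(\theta)\in SO(2).
$$
Let $r$ be the first row of $\Phi$. Define
$$
b=\|r\|^2,\qquad X=\Phi^{-1}N\Phi=Jr^{\top}r,\qquad c(E)=\frac12\int_\T b\,d\theta .
$$
Then
\begin{equation}\label{X}
\|X\|=b,\qquad X-\tfrac12 bJ\in\cS,\qquad c(E)\ge\tfrac12 .
\end{equation}
To see the last inequality, note that the second row of $\Phi(\theta+\alpha)R(\theta)=A(E,\theta)\Phi(\theta)$ is $r(\theta)$. Since $\det\Phi(\theta+\alpha)=1$, this gives $b(\theta)b(\theta+\alpha)\ge1$, and so $b(\theta)+b(\theta+\alpha)\ge2$.

\subsection{Three trace estimates}
Item i) below is the argument of \cite[Theorem 2.2]{KS17}, applied to the phase. Item ii) is its counterpart in the gaps, and item iii) is a bound from Kotani theory on the absolutely continuous spectrum.

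\begin{lemma}\label{Ltr}
i) If $v$ is absolutely continuous, then $|S_+(\beta)\setminus S_-(\beta)|\le2\|v'\|_{L^1}$ for every rational $\beta$.

ii) Let $H$ be bounded and self-adjoint, and let $B\ge0$ have finite rank. Then
$$
\big|\{E\in\R\setminus\sigma(H):\|B^{1/2}(H-E)^{-1}B^{1/2}\|>\tfrac14\}\big|\le8\Tr B .
$$

iii) Let $\alpha$ be irrational. For almost every $E\in\cZ$ there is a frame $\Phi(E,\cdot)$, jointly measurable in $(E,\theta)$, such that
\begin{equation}\label{trac}
\int_{\cZ}\int_\T|g(\theta)|\,b(E,\theta)\,d\theta\,dE\le2\pi\|g\|_{L^1}\qquad\text{for all } g\in L^1(\T).
\end{equation}
\end{lemma}

\begin{proof}
i) By periodicity we may take $\theta\in[0,1/q]$. Let $[V(j)-B(j),V(j)+B(j)]$ be the range of $v$ on the arc $j\beta+[0,1/q]$. These $q$ arcs tile $\T$, so the diagonal matrix $B$ satisfies $2\Tr B\le\|v'\|_{L^1}$. Fix $k$, and let $H_0$ be the fiber operator with potential $V$. Then $H_0-B\le H_{\beta,\theta}(k)\le H_0+B$, and therefore
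$$
\sum_{j=1}^q|\lambda_j(k,\T)|\le\Tr(H_0+B)-\Tr(H_0-B)\le\|v'\|_{L^1}.
$$
If $E\in S_+(\beta)\setminus S_-(\beta)$, then $|D_\beta(E,\theta)|=2$ for some $\theta$. So $E$ lies in one of the sets $\lambda_j(0,\T)$, $\lambda_j(\pi,\T)$.

ii) Suppose that $B^{1/2}(H-E)^{-1}B^{1/2}$ has an eigenvalue $\mu$ with $|\mu|>1/4$. Then $E$ is an eigenvalue of $H+tB$ with $t=-1/\mu\in(-4,4)$. Outside $\sigma(H)$ the eigenvalues of $H+tB$ are discrete and lie on countably many analytic branches. The derivatives of these branches are $\langle B\psi,\psi\rangle\ge0$, with orthonormal eigenvectors $\psi$. For each $t$ their sum is at most $\Tr B$. Integration over $t$ gives the bound.

iii) Let $m(E,\theta)$ be as in fact iii), and put $z(\theta)=-m(E,\theta-\alpha)$. This point lies in the lower half-plane. The eigenvalue equation gives
$$
z(\theta+\alpha)=E-v(\theta)-1/z(\theta),
$$
which is the M\"obius action of $A(E,\theta)$. Let $\Phi(E,\theta)\in SL(2,\R)$ be the upper triangular matrix with positive diagonal that maps $-i$ to $z(\theta)$. Then $R(\theta)$ fixes $-i$, so $\Phi$ is a frame.

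The second row of $\Phi(E,\theta+\alpha)$ has squared length $1/|\im z(\theta+\alpha)|$. Hence
$$
b(E,\theta)=\frac1{\im m(E,\theta)}=2\im\langle(H_{\alpha,\theta}-E-i0)^{-1}\delta_0,\delta_0\rangle .
$$
The right side is $2\pi$ times the density of the absolutely continuous part of a probability measure. Thus $\int_\cZ b\,dE\le2\pi$ for almost every $\theta$, and \eqref{trac} follows.
\end{proof}

\subsection{Auxiliary lemmas}

\begin{lemma}\label{Lprod}
Let $W_j,W_j'$, $0\le j<q$, be matrices with $\sum\|W_j\|\le C$ and $\sum\|W'_j\|\le C$. Suppose that $\|\sum_{j<m}(W_j-W'_j)\|\le\ve$ for all $m\le q$. Then
$$
\Big\|\prod_{j<m}(I+W_j)-\prod_{j<m}(I+W'_j)\Big\|\le(1+2C)e^{2C}\ve,\qquad m\le q .
$$
\end{lemma}

\begin{proof}
Put $P_j=\prod_{j<i<m}(I+W_i)$, $Q_j=\prod_{i<j}(I+W_i')$ and $T_j=\sum_{i<j}(W_i-W'_i)$. The difference of the two products is
$$
\sum_{j<m}P_j(T_{j+1}-T_j)Q_j=P_{m-1}T_mQ_{m-1}+\sum_{0<j<m}(P_{j-1}T_jQ_{j-1}-P_jT_jQ_j).
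$$
It remains to use the bounds $\|P_j\|,\|Q_j\|\le e^C$, $\|P_{j-1}-P_j\|\le e^C\|W_j\|$ and $\|Q_j-Q_{j-1}\|\le e^C\|W'_{j-1}\|$.
\end{proof}

We will mostly take $W'_j=x_jJ$ with $x_j=O(1/q)$. In that case the second product equals the rotation $\exp(J\sum_{j<m}x_j)$ up to $O(1/q)$.

The next lemma is a version of Last's inequality \cite{L93}.

\begin{lemma}\label{Lup}
Let continuous functions $v_n$ converge uniformly to $v$, let fractions $\beta_n=p_n/q_n$ converge to an irrational $\alpha$, and let $\theta_n\in\T$. Let $e^{q_n\gamma_n(E)}$ be the spectral radius of the monodromy matrix of $H_n=H^{v_n}_{\beta_n,\theta_n}$. Then
$$
\gamma_n\to L\ \text{ in } L^1_{loc}(\R),\qquad |\sigma(H_n)\setminus\cZ|\to0 .
$$
\end{lemma}

\begin{proof}
The $l$-th moment of the density of states of $H_n$ is the average of $\langle(H^{v_n}_{\beta_n,\theta})^l\delta_0,\delta_0\rangle$ over the grid $\theta\in\theta_n+q_n^{-1}\Z$. This function of $\theta$ converges uniformly to $\langle H_{\alpha,\theta}^l\delta_0,\delta_0\rangle$, and $q_n\to\infty$. So the densities of states converge weakly to that of $H_{\alpha,\theta}$. Their supports lie in one compact interval.

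For a bounded interval $I$, the map $x\mapsto\log|\cdot-x|$ is continuous with values in $L^1(I)$. Hence fact ii) gives $\gamma_n\to L$ in $L^1(I)$. Since $\gamma_n=0$ on $\sigma(H_n)$, we get $\int_{\sigma(H_n)}L\,dE\to0$. As $L>0$ outside $\cZ$, the second statement follows.
\end{proof}

For the opposite inclusion we will show that the discriminant is locally a cosine that does not depend on the phase. For the discriminant $D$ of an operator of period $q$, and for $c>0$, put
$$
\Delta(D,E,c)=\min_{\varphi\in\R}\ \max_{0\le s\le2\pi,\ \theta\in\T}\big|D(E+s/q,\theta)-2\cos(\varphi-cs)\big| .
$$

\begin{lemma}\label{Lcos}
Let $D_n$ be discriminants with periods $q_n\to\infty$. Let $K$ be a bounded measurable set and let $c:K\to[\frac12,\infty)$ be measurable. Suppose that $\Delta(D_n,E,c(E))\to0$ in measure on $K$. Then, for $0<\eta<1$,
$$
\limsup_{n\to\infty}\big|\{E\in K:\max_\theta|D_n(E,\theta)|>2-\eta\}\big|\le2\sqrt\eta\,|K| .
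$$
\end{lemma}

\begin{proof}
Let $F_n=\{E\in\R:\max_\theta|D_n(E,\theta)|>2-\eta\}$. Suppose that $\Delta(D_n,E,c)<\eta$, with minimizer $\varphi$. Then $E+s/q_n\in F_n$ implies $|\cos(\varphi-cs)|>1-\eta$.

The set $\{x:|\cos x|>1-\eta\}$ fills at most the fraction $\sqrt\eta$ of each interval of length $\pi$. For $0\le s\le2\pi$ the argument $\varphi-cs$ runs over an interval of length at least $\pi$. So $E+s/q_n\in F_n$ for at most the fraction $2\sqrt\eta$ of these $s$. Integrating over $E\in K$, we obtain
$$
\frac1{2\pi}\int_0^{2\pi}|F_n\cap(K+s/q_n)|\,ds\le2\sqrt\eta\,|K|+o(1).
$$
Finally, $|K\sd(K+h)|\to0$ as $h\to0$.
\end{proof}

\section{Proof of the main results}\label{S4}

In this section $v$ is absolutely continuous. We write $\beta=p/q$ for $\beta_n=p_n/q_n$, and limits are taken as $n\to\infty$.

\subsection{The intersection spectrum}
We use the frames of Lemma \ref{Ltr}.iii. By \eqref{trac}, the functions $b$ and $v'b$ are integrable in $\theta$ for almost every $E\in\cZ$.

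\begin{proposition}\label{Pcos}
$\Delta(D_{\beta_n},E,c(E))\to0$ in measure on $\cZ$.
\end{proposition}

\begin{proof}
We omit $E$ from the notation and put
$$
R_j=\prod_{i<j}R(\theta+i\alpha),\qquad X_j=R_j^{-1}X(\theta+j\alpha)R_j,\qquad \Omega_n=\Phi(\theta)^{-1}\Phi(\theta+q\alpha).
$$
Translations are continuous for convergence in measure, and $q\alpha\to0$ in $\T$. Hence $\Omega_n\to I$ in measure on $\cZ\times\T$. For any real numbers $w_j$,
\begin{equation}\label{pert}
\prod_{j<q}A(E,\theta+j\alpha)(I+w_jN)=\Phi(\theta)\,\Omega_nR_q\Big(\prod_{j<q}(I+w_jX_j)\Big)\Phi(\theta)^{-1}.
\end{equation}

\emph{Step 1: averages.} Let $g=1$ or $g=v'$. Apply Birkhoff's theorem to the measure preserving map $(\theta,O)\mapsto(\theta+\alpha,R(\theta)O)$ of $\T\times SO(2)$ and to the function $g(\theta)O^{-1}X(\theta)O$. It shows that the limit
$$
Y_g(\theta)=\lim_{m\to\infty}\frac1m\sum_{j<m}g(\theta+j\alpha)X_j
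$$
exists for almost every $(E,\theta)$, and that $Y_g(\theta)=R(\theta)^{-1}Y_g(\theta+\alpha)R(\theta)$. Consequently, almost everywhere,
\begin{equation}\label{avg}
\max_{m\le q}\Big\|\sum_{j<m}\big(g(\theta+j\alpha)X_j-Y_g\big)\Big\|=o(q).
\end{equation}
Birkhoff's theorem for the rotation and \eqref{X} also give
\begin{equation}\label{avg2}
\sum_{j<q}|g(\theta+j\alpha)|\,\|X_j\|=O(q),\qquad Y_g=\Big(\frac12\int_\T gb\,d\theta\Big)J+Y_g^s,\quad Y^s_g\in\cS .
\end{equation}

\emph{Step 2: $Y_g^s=0$ almost everywhere.} The norm $\|Y^s_g(\theta)\|$ is invariant under the rotation, so it depends only on $E$. Let $F$ be the set of $E\in\cZ$ where it is positive. By \eqref{rot}, $Y_g^s(\theta)=Y_g^s(\theta+q\alpha)R_q^2$. Hence $R_q^2\to I$ in measure on $F\times\T$. In other words, the distance from $R_q$ to $\{\pm I\}$ tends to zero in measure. By \eqref{pert} with $w_j=0$,
$$
A_q^\alpha(E,\theta)^2\to I\quad\text{in measure on }F\times\T.
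$$

Fix $s\in\R$. Since $|F\sd(F+s/q)|\to0$, also $A^\alpha_q(E+s/q,\theta)^2\to I$ in measure on $F\times\T$. On the other hand, we may use \eqref{pert} with $w_j=-s/q$. By \eqref{avg}, \eqref{avg2} and Lemma \ref{Lprod}, $\prod_{j<q}(I-sX_j/q)\to e^{-sY_1}$ almost everywhere. Therefore
$$
A^\alpha_q(E+s/q,\theta)^2\to\Phi e^{-2sY_1}\Phi^{-1}\quad\text{in measure on }F\times\T.
$$
Thus, almost everywhere on $F\times\T$, we have $e^{-2sY_1}=I$ for all rational $s$, and so $Y_1=0$. But the coefficient of $J$ in $Y_1$ is $c(E)\ge1/2$. Hence $|F|=0$. We have shown that almost everywhere
$$
Y_1=cJ,\qquad Y_{v'}=aJ,\qquad\text{where } c=c(E),\quad a=\frac12\int_\T v'b\,d\theta .
$$

\emph{Step 3: the discriminant.} Let $0\le t\le1$. The matrix $M_\beta(E+s/q,\theta+t/q)$ is the product \eqref{pert} with
$$
w_j=v(\theta+j\alpha+h_j)-v(\theta+j\alpha)-s/q,\qquad h_j=t/q+j(\beta-\alpha).
$$
By \eqref{cf}, $|h_j|\le2/q$. Put
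$$
\rho_q(x)=q\int_{|y|\le2/q}|v'(x+y)-v'(x)|\,dy .
$$
Then $\|\rho_q\|_{L^1}\to0$. For all $s$ and $t$,
$$
\sum_{j<q}\big|w_j-h_jv'(\theta+j\alpha)+s/q\big|\,\|X_j\|\le e_n:=\frac1q\sum_{j<q}(\rho_qb)(\theta+j\alpha).
$$
The trace estimate \eqref{trac} gives $\int_\cZ\int_\T e_n\le2\pi\|\rho_q\|_{L^1}\to0$.

It suffices to show that every subsequence has a further subsequence along which $\Delta\to0$ almost everywhere on $\cZ$. So we may assume that $e_n\to0$ and $\Omega_n\to I$ almost everywhere. For almost every $E\in\cZ$ we can now fix one $\theta$ at which these two limits and the conclusions of Steps 1 and 2 hold.

The sequence $h_j$ is monotone and is $O(1/q)$. So \eqref{avg} and summation by parts give
$$
\max_{m\le q}\Big\|\sum_{j<m}\big(w_jX_j-(ah_j-cs/q)J\big)\Big\|\to0,
$$
while $\sum_{j<q}\|w_jX_j\|=O(1)$ by \eqref{avg2}. Both relations are uniform for $t\in[0,1]$ and bounded $s$. Lemma \ref{Lprod} and \eqref{pert} now give, with the same uniformity,
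\begin{equation}\label{Dcos}
D_\beta(E+s/q,\theta+t/q)=2\cos(\varphi_n+at-cs)+o(1).
\end{equation}
Here $\varphi_n$ is the angle of $R_q$ plus $a(\beta-\alpha)q(q-1)/2$. It does not depend on $s$ or $t$.

\emph{Step 4: $a=0$.} We use \eqref{Dcos} for $|s|\le s_*=1+(\pi+|a|)/c$. The function $\cos(\varphi_n-cs)$ changes sign at some $s_n\in[0,\pi/c]$. The zeros of $D_\beta(\cdot,\theta)$ are the numbers $\lambda_j(\pi/2,\theta)$. So for large $n$ there is an index $j$ such that the continuous function
$$
s(t)=q\big(\lambda_j(\pi/2,\theta+t/q)-E\big)
$$
satisfies $s(0)=s_n+o(1)$.

As long as $|s(t)|\le s_*$, formula \eqref{Dcos} shows that $\varphi_n+at-cs(t)$ is within $o(1)$ of $\pi/2+\pi\Z$. By continuity, $s(t)=s_n+at/c+o(1)$. In particular $|s(t)|$ does not reach $s_*$, and this formula holds on all of $[0,1]$. But $s(1)=s(0)$ by periodicity. Hence $a=0$.

The points $\theta+t/q$, $0\le t\le1$, cover a period of $D_\beta$ in the phase. So \eqref{Dcos} with $a=0$ says that $\Delta(D_\beta,E,c)\to0$.
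\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{Pcos} and Lemma \ref{Lcos} give
$$
\limsup|\cZ\setminus S_-(\beta_n)|\le2\sqrt\eta\,|\cZ|
$$
for every $\eta\in(0,1)$. So $|\cZ\setminus S_-(\beta_n)|\to0$. The phases in Lemma \ref{Lup} are arbitrary, so $\sup_\theta|\sigma(H_{\beta_n,\theta})\setminus\cZ|\to0$. Both statements of the theorem follow, since $S_-(\beta_n)\subset\sigma(H_{\beta_n,\theta})$ for all $\theta$.
\end{proof}

\subsection{The Lebesgue measure of the spectrum}
Cutting off a generalized eigenfunction is a standard step in this problem; see \cite{AMS90,JK02,JMa14}. We combine it with Lemma \ref{Ltr}.ii, which controls the non-Lipschitz part of $v$.

\begin{proof}[Proof of Theorem \ref{T2}]
i) Suppose that $E_n\in S_+(\beta_n)$ and $E_n\to E$ along a subsequence. Take Bloch solutions at the energies $E_n$, shifted and normalized so that $|u_n(0)|=\|u_n\|_\infty=1$. Along a further subsequence the phases converge and the solutions converge pointwise. By fact v), $E\in\Sigma$. Hence $S_+(\beta_n)$ eventually lies in any neighborhood of $\Sigma$, and $|S_+(\beta_n)\setminus\Sigma|\to0$.

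Theorem \ref{T1} gives $|\cZ\setminus S_+(\beta_n)|\to0$. It remains to prove that
\begin{equation}\label{goal}
|(\Sigma\setminus\cZ)\setminus S_+(\beta_n)|\to0 .
\end{equation}

\emph{Step 1: removal of a small set of energies.} Fix $\kappa\in(0,1)$. Write $v=v_1+v_2$, where $v_1$ has a Lipschitz constant $\Lambda\ge1$ and $\|v_2'\|_{L^1}\le\kappa$. Fix $\ve>0$ such that $1/\ve$ is an integer and
$$
\xi:=4\Lambda\ve/\kappa\le1/200 .
$$
For integers $0\le i<1/\ve$ put $\theta_i=i\ve/q$ and $G_i(E)=(H_{\beta,\theta_i}-E)^{-1}$. Define diagonal operators $B_i$ on $\ell^2(\Z)$ by
$$
B_i(j)=\int_{|y|\le4\ve/q}|v_2'(\theta_i+j\beta+y)|\,dy\quad\text{if } -q\le j<2q,
$$
and $B_i(j)=0$ otherwise. The points $\theta_i+j\beta$ with $0\le j<q$ form a grid of step $\ve/q$ in $\T$. Hence $\sum_i\Tr B_i=24\|v_2'\|_{L^1}\le24\kappa$.

Let $F_n$ be the set of $E\in\Sigma\setminus\cZ$ such that
\begin{gather}
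\dist(E,S_+(\beta))\ge\kappa/q,\label{ca}\\
\|B_i^{1/2}G_i(E')B_i^{1/2}\|\le\tfrac14\quad\text{for all $i$ and for } E'\in\{E,\,E+\kappa/(2q)\}.\label{cb}
\end{gather}
Condition \eqref{ca} removes measure at most $2\kappa$ from the complement of $S_+(\beta)$. By Lemma \ref{Ltr}.ii, condition \eqref{cb} removes at most $384\kappa$ more. Since $\kappa$ is arbitrary, \eqref{goal} will follow from $|F_n|\to0$.

Let $e^{q\gamma_{n,i}(E)}$ be the spectral radius of $M_\beta(E,\theta_i)$. The number of indices $i$ is fixed. By Lemma \ref{Lup} and a passage to subsequences, we may assume that $\gamma_{n,i}(E)\to L(E)$ for all $i$ and almost every $E$. It suffices to show that such an $E$ belongs to only finitely many $F_n$. Suppose that it belongs to infinitely many, and let $n$ run through those indices. Note that $L=L(E)>0$, and $\|G_i(E)\|\le q/\kappa$ by \eqref{ca}.

\emph{Step 2: decay of the Green function.} We claim that for each $\tau\in(0,1)$ there is $\delta>0$ such that, for large $n$ and all $i$,
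\begin{equation}\label{dec}
|G_i(E)(j,l)|\le e^{-\delta q}\qquad\text{if }\ \tau q\le|j-l|\le q .
\end{equation}

Let $\eta>0$. By fact iv), $\sup_\theta\|A^\alpha_{m_0}(E,\theta)\|<e^{m_0(L+\eta)}$ for some $m_0$. This inequality persists for frequencies near $\alpha$. Hence $\|A_m^\beta(E,\theta)\|\le C_\eta e^{m(L+\eta)}$ for all $m,\theta$ and all large $n$.

By symmetry we may take $j>l$. The column $G_i(E)(\cdot,l)$ solves the eigenvalue equation to the right of $l$ and decays there. So its pair of values at $(l+q+1,l+q)$ is $\pm e^{-q\gamma_{n,i}}$ times its pair of values at $(l+1,l)$. We go back from $l+q$ to $j$ by an inverse transfer matrix of length at most $(1-\tau)q$. This gives
$$
|G_i(E)(j,l)|\le C_\eta\,e^{(1-\tau)q(L+\eta)}\,e^{-q\gamma_{n,i}}\,q/\kappa .
$$
Since $\gamma_{n,i}\to L>0$, we obtain \eqref{dec} by taking $\eta$ small.

\emph{Step 3: a cut-off solution.} Let $\nu=\lfloor\ve q\rfloor$. Since $E\in\Sigma$, fact v) provides a non-zero bounded solution $u$ of $H_{\alpha,\theta}u=Eu$ for some $\theta$. Normalize $u$ so that its $\ell^2$ norm equals $1$ on some block $[m-\nu,m+\nu]$ and is at most $2$ on every block of that length.

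Write the phase at the center of this block as $\theta_i+m'\beta+h$, with $0\le m'<q$ and $0\le h<\ve/q$. After renumbering the sites we may assume that $m=m'$. The potential at the site $j$ is then
$$
v\big(\theta_i+j\beta+h+(j-m)(\alpha-\beta)\big).
$$
Let $I_0=[m-3\nu,m+3\nu]$. This interval lies in $[-q,2q)$ and has length at most $q$. For $j\in I_0$ the argument above differs from $\theta_i+j\beta$ by at most $4\ve/q$.

Let $\chi$ equal $1$ for $|j-m|\le2\nu$, equal $0$ for $|j-m|\ge3\nu$, and be linear in between. Then $\psi=\chi u$ satisfies
\begin{equation}\label{cut}
(H_{\beta,\theta_i}+W-E)\psi=f .
\end{equation}
Here $f$ is supported in $2\nu\le|j-m|\le3\nu$, and $\|f\|\le7/\nu$. The operator $W=W_1+W_2$ is diagonal and supported in $I_0$, with
$$
|W_1|\le4\Lambda\ve/q=\xi\kappa/q,\qquad |W_2|\le B_i .
$$

\emph{Step 4: the contradiction.} Write $G=G_i(E)$ and $B=B_i$. By \eqref{ca} and the spectral theorem,
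$$
G_i\big(E+\kappa/(2q)\big)-G\ge\frac{\kappa}{3q}\,G^2 .
$$
Together with \eqref{cb}, this gives $\|GB^{1/2}\|^2\le3q/(2\kappa)$.

Define $T:\ell^2\to\ell^2\oplus\ell^2$ by $Ty=(B^{1/2}y,(\xi\kappa/q)^{1/2}y)$. Then $W=T^*UT$ with $\|U\|\le1$, and
$$
\|TGT^*\|\le\tfrac14+2(3\xi/2)^{1/2}+\xi\le\tfrac12,\qquad \|TG\|^2\le(\tfrac32+\xi)q/\kappa\le2q/\kappa .
$$
Equation \eqref{cut} reads $\psi=Gf-GW\psi$. Applying $T$, we get $\|T\psi\|\le2\|TG\|\,\|f\|$. Iterating the equation $r$ times, we get
\begin{equation}\label{iter}
\psi=\sum_{k<r}(-GW)^kGf+(-GW)^r\psi .
\end{equation}
Since $(GW)^r\psi=GT^*U(TGT^*U)^{r-1}T\psi$, the last term has norm at most
$$
2^{2-r}\|TG\|^2\|f\|\le56\cdot2^{-r}q/(\kappa\nu).
$$
As $q/\nu\to1/\ve$, we can fix $r$, independent of $n$, so that this is at most $1/2$ for large $n$.

Now evaluate the sum in \eqref{iter} at a site $j$ with $|j-m|\le\nu$. It expands into chains in $I_0$ that lead from $j$ to the support of $f$ in at most $r$ steps. Each chain has a step of length between $\nu/r$ and $q$. By \eqref{dec}, the corresponding entry of $G$ is exponentially small in $q$. The other factors and the number of chains are bounded by powers of $q$. So the sum tends to zero in $\ell^2([m-\nu,m+\nu])$. But $\psi$ has norm $1$ on this block. This contradiction proves \eqref{goal}.

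ii) Pass to the limit in Lemma \ref{Ltr}.i, using item i) and Theorem \ref{T1}.
\end{proof}

\section{Potentials of lower regularity}\label{S5}

\subsection{Two properties of the bands}
Consider a potential $V\in\R^q$ of period $q$.

First, \emph{each band has length at most $2\pi/q$}. Indeed, the fiber operator is unitarily equivalent to the matrix with the phases $e^{\pm ik/q}$ on all edges. The derivative of that matrix in $k$ has norm at most $2/q$.

Second, \emph{the $q$ bands are disjoint whenever $\mathcal P(V)\ne0$, where $\mathcal P$ is a non-zero polynomial}. By fact i), it is enough that the fiber operators at $k=0$ and $k=\pi$ have simple spectra. Let $\mathcal P$ be the product of the algebraic discriminants of their characteristic polynomials. It does not vanish when the entries of $V$ are far apart.

\subsection{Passing to the next approximant}
A matrix $M\in SL(2,\R)$ with $|\Tr M|<2$ has exactly one fixed point in the lower half-plane. Let $\Phi[M]\in SL(2,\R)$ be the upper triangular matrix with positive diagonal that maps $-i$ to this point. It depends smoothly on $M$.

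We call a compact set $K\subset\R$ \emph{elliptic for $(\beta,v)$ with constant $\Lambda$} if
$$
|D^v_\beta(E,\theta)|<2,\qquad\|\Phi[M_\beta(E,\theta)]\|^2\le\Lambda\qquad\text{on } K\times\T .
$$
In particular $K\subset S_-^v(\beta)$. By compactness, the first condition implies the second for some $\Lambda$.

\begin{lemma}\label{Lstep}
Let $v\in C^\infty(\T)$ and $\beta=p/q$, and let $K$ be elliptic for $(\beta,v)$ with constant $\Lambda$. Let $\tilde\beta=P/Q$ run through a sequence of fractions with $Q\to\infty$ and $\tilde\beta-\beta=O(1/Q)$. Put $x_j=\theta+j\tilde\beta$. Let $w=w_Q$ be real continuous functions such that, uniformly in $\theta$ and in $g$ from bounded subsets of $C^2(\T)$,
\begin{equation}\label{w}
\|w\|_\infty=O(1/Q),\quad\ \sum_{j<Q}|w(x_{j+1})-w(x_j)|\to0,\quad\ \sum_{j<Q}w(x_j)g(x_j)\to0 .
\end{equation}
Then the following holds for the potential $v+w$ and the frequency $\tilde\beta$.

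i) For large $Q$, all transfer matrices of length at most $Q$ have norm at most $\Lambda+1$ on $K\times\T$.

ii) For $0<\eta<1$,
$$
\limsup_{Q\to\infty}\big|\{E\in K:\max_\theta|D^{v+w}_{\tilde\beta}(E,\theta)|>2-\eta\}\big|\le2\sqrt\eta\,|K| .
$$
\end{lemma}

\begin{proof}
All estimates below are uniform in $E\in K$, $\theta\in\T$ and $0\le s\le2\pi$.

Since $M_\beta(x+\beta)=A(x)M_\beta(x)A(x)^{-1}$, the map $\Phi(x)=\Phi[M_\beta(x)]$ is a smooth frame for the frequency $\beta$. The loops $A$ and $\Phi$ are contractible in $SL(2,\R)$. Hence $R(x)=e^{\varphi(x)J}$ with a smooth real function $\varphi$ on $\T$.

Put $\delta=\tilde\beta-\beta$ and $\tilde w=w-s/Q$. Taylor's formula gives
$$
\Phi(x+\tilde\beta)^{-1}A(x)\big(I+\tilde w(x)N\big)\Phi(x)=R(x)\big(I+\delta W(x)+\tilde w(x)X(x)+O(Q^{-2})\big),
$$
where $W(x)=-R(x)^{-1}(\Phi^{-1}\Phi')(x+\beta)R(x)$ is smooth and traceless. Let $R_j=\prod_{i<j}R(x_i)$, and for a matrix function $F$ write $F_j=R_j^{-1}F(x_j)R_j$. The transfer matrix of length $m$ at the energy $E+s/Q$ is
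\begin{equation}\label{slow}
\Phi(x_m)R_m\Big(\prod_{j<m}\big(I+\delta W_j+\tilde w(x_j)X_j+O(Q^{-2})\big)\Big)\Phi(\theta)^{-1}.
\end{equation}

We claim that for every smooth $S:\T\to\cS$,
\begin{equation}\label{osc}
\sum_{j<m}S_j=O(1),\qquad m\le Q .
\end{equation}
On smooth $\cS$-valued functions put $(\mathcal UY)(x)=R(x)^{-1}Y(x+\beta)R(x)$. By \eqref{rot}, $\mathcal U^q$ is right multiplication by the square of the rotation $\Phi^{-1}M_\beta\Phi$. This square is never $I$, because $|D_\beta|<2$. So $\mathcal U^q-1$ is invertible, and therefore $\mathcal U-1$ is invertible. Write $S=\mathcal UY-Y$. Since $Y(x_j+\beta)=Y(x_{j+1})+O(1/Q)$, we get $S_j=Y_{j+1}-Y_j+O(1/Q)$. This proves \eqref{osc}.

Apply \eqref{osc} to the symmetric parts of $W$ and $X$. Summation by parts and the first two conditions in \eqref{w} show that the symmetric part of $\sum_{j<m}(\delta W_j+\tilde w(x_j)X_j)$ is $o(1)$ for all $m\le Q$. By Lemma \ref{Lprod}, the inner product in \eqref{slow} is within $o(1)$ of a rotation. Taking $s=0$ gives item i).

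For $m=Q$ we have $\Phi(x_Q)=\Phi(\theta)$. Let $y(x)$ be the coefficient of $J$ in $W(x)$. The trace of \eqref{slow} is $2\cos\Theta+o(1)$, where
$$
\Theta=\sum_{j<Q}\Big(\varphi(x_j)+\delta y(x_j)+\tfrac12\big(w(x_j)-s/Q\big)b(x_j)\Big).
$$
The points $x_j$ form a grid of step $1/Q$, so $\sum_{j<Q}g(x_j)=Q\int_\T g+o(1)$ for smooth $g$. With the third condition in \eqref{w}, this yields
$$
\Theta=Q\int_\T(\varphi+\delta y)\,dx-c(E)s+o(1).
$$
The first term does not depend on $\theta$ or $s$. Item ii) now follows from Lemma \ref{Lcos}.
\end{proof}

\subsection{Construction of the examples}

\begin{proof}[Proof of Theorem \ref{T3}]
We choose the partial quotients $a_n$ of $\alpha$ successively. Recall that $\beta_1=1/a_1$, $q_{n+1}=a_{n+1}q_n+q_{n-1}$ and $|p_{n+1}q_n-p_nq_{n+1}|=1$. Put $\eta_n=4^{-n}/100$, so that $\sum_{n\ge1}5\sqrt{\eta_n}=1/2$.

Both constructions start with $v_1=0$. For this potential and $|E|\le1$, the matrix $A=A(E)$ satisfies $|\Tr A|\le1$. For all but finitely many such $E$ we have $|\Tr A^{q_1}|<2$ and $\Phi[A^{q_1}]=\Phi[A]$. So for every $q_1$ there is a set $K_1\subset[-1,1]$ with $|K_1|\ge3/2$ that is elliptic for $(\beta_1,v_1)$. Its constant $\Lambda_1$ does not depend on $q_1$.

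\medskip

i) Define in advance
$$
\Lambda_{n+1}=\max\big\{\|\Phi[M]\|^2:\ \|M\|\le2(\Lambda_n+1)^2,\ |\Tr M|\le2-\eta_n/2\big\}.
$$
Suppose that $\beta_1,\dots,\beta_n$, a smooth function $v_n$ and a set $K_n\subset[-1,1]$ have been chosen so that
\begin{equation}\label{ind}
K_n\text{ is elliptic for }(\beta_n,v_n)\text{ with constant }\Lambda_n,\qquad q_n\ge16(\Lambda_n+1)/\eta_n .
\end{equation}
For $n=1$ this holds if $q_1$ is large. Write $q=q_n$. The inductive step has three parts.

\emph{Choice of a periodic potential.} Take a $q$-periodic potential $V$ with disjoint bands and $|V(j)-v_n(j\beta_n)|\le1/(2q)$. Its spectrum $\sigma_V$ contains no interval of length $7/q$. By compactness there is $r_n>0$ such that
\begin{equation}\label{rn}
\max_{0\le t\le7/q}\dist(E,\sigma_V+t)>r_n\qquad\text{for all } E\in\R .
\end{equation}

\emph{Choice of $a_{n+1}$.} We require
$$
q_{n+1}\ge\max\{2q_n,\ 16/r_n,\ 16(\Lambda_{n+1}+1)/\eta_{n+1}\}.
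$$
We also apply Lemma \ref{Lstep} with $\tilde\beta=\beta_{n+1}$ and $w=0$. If $a_{n+1}$ is large, then its item i) holds with the bound $\Lambda_n+1$, and the compact set
$$
K_{n+1}=\{E\in K_n:\max_\theta|D^{v_n}_{\beta_{n+1}}(E,\theta)|\le2-\eta_n\}
$$
satisfies $|K_n\setminus K_{n+1}|\le5\sqrt{\eta_n}$.

\emph{Choice of $v_{n+1}$.} Take $0<h<1/(2qq_{n+1})$ so small that $v_n$ varies by at most $1/(2q)$ over distances at most $h$. Let $0\le\chi\le1$ be smooth, supported in $(-h,h)$, and equal to $1$ on $[-h/2,h/2]$. Let $t:\R\to[0,7/q]$ be a smooth function that maps $[-h/2,h/2]$ onto $[0,7/q]$. Put
$$
v_{n+1}(j\beta_n+y)=(1-\chi(y))\,v_n(j\beta_n+y)+\chi(y)\big(V(j)+t(y)\big),\qquad|y|<h,
$$
and $v_{n+1}=v_n$ elsewhere. Then $\|v_{n+1}-v_n\|_\infty\le8/q$.

We check \eqref{ind} for $n+1$. Since $q$ and $q_{n+1}$ are coprime, every non-integer multiple of $1/q_{n+1}$ is at distance at least $1/(qq_{n+1})>2h$ from $q^{-1}\Z$. So on each orbit of the rotation by $\beta_{n+1}$ the potential has changed at no more than one point. The monodromy matrix therefore acquires at most one factor $I+\zeta N$, with $|\zeta|\le8/q$.

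On $K_{n+1}\times\T$ its norm is now at most $2(\Lambda_n+1)^2$. By cyclicity of the trace, the discriminant changes by at most $8(\Lambda_n+1)/q\le\eta_n/2$. Thus $K_{n+1}$ is elliptic for $(\beta_{n+1},v_{n+1})$ with constant $\Lambda_{n+1}$. This completes the induction.

The functions $v_n$ converge uniformly to a continuous $v$, and
$$
\|v-v_{n+1}\|_\infty\le16/q_{n+1}\le r_n .
$$
At the frequency $\beta_n$, the function $v_{n+1}$ produces each potential $V+t$, $0\le t\le7/q_n$, at some phase. By \eqref{rn}, $S^v_-(\beta_n)=\varnothing$.

On the other hand, $K_n\subset S_-^{v_n}(\beta_n)$ and $|K_n|\ge1$. Lemma \ref{Lup} gives $|K_n\setminus\cZ|\to0$. Hence $|\cZ|\ge1$.

\medskip

ii) Suppose that $\beta_1,\dots,\beta_{2k-1}$ and a trigonometric polynomial $v_k$ have been chosen, together with a set $K_k\subset[-1,1]$ that is elliptic for $(\beta_{2k-1},v_k)$. We take $a_{2k}$ large and $a_{2k+1}=2$. Write
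$$
q=q_{2k-1},\qquad q'=q_{2k},\qquad Q=q_{2k+1}=2q'+q .
$$
Put $v_{k+1}=v_k+w$, where
$$
w(\theta)=\frac{C}{q'}\cos(2\pi q'\theta)+u(\theta),\qquad C=5+\|v_k'\|_\infty .
$$
Here $u$ is a real trigonometric polynomial with $\|u\|_{C^1}\le(q')^{-2}$. By interpolation we choose it so that $\mathcal P\ne0$ for the potential $j\mapsto v_{k+1}(j\beta_{2k})$.

\emph{The set $S_-^{v_{k+1}}(\beta_{2k})$ is finite.} The value of $\mathcal P$ on the potential $j\mapsto v_{k+1}(\theta+j\beta_{2k})$ is a non-zero trigonometric polynomial in $\theta$. So two bands touch only at finitely many pairs $(E,\theta)$.

Suppose that some other energy $E$ belongs to $S^{v_{k+1}}_-(\beta_{2k})$. The closed sets $\{\theta:E\in\sigma_j(\theta)\}$ are then disjoint and cover $\T$. So $E\in\sigma_j(\theta)$ for one $j$ and all $\theta$. But at every site the potential with $\theta=0$ exceeds the potential with $\theta=1/(2q')$ by at least
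$$
\big(2C-\tfrac12\|v_k'\|_\infty\big)/q'-2(q')^{-2}>2\pi/q' .
$$
Hence $\sigma_j(0)$ and $\sigma_j(1/(2q'))$ are disjoint, a contradiction.

By compactness, small uniform changes of the potential keep $S_-(\beta_{2k})$ inside any given neighborhood of this finite set. So there is $r_k>0$ such that
\begin{equation}\label{rk}
\|v-v_{k+1}\|_\infty\le r_k\quad\text{implies}\quad|S_-^v(\beta_{2k})|\le1/k .
\end{equation}

\emph{Most of $K_k$ is elliptic at the next approximant.} Let $a_{2k}\to\infty$ and $\tilde\beta=\beta_{2k+1}$. We have
$$
|\tilde\beta-\beta_{2k-1}|=2/(qQ),\qquad q'\tilde\beta\equiv\pm1/Q\pmod 1 .
$$
Thus $w=O(1/Q)$ and $w(x_{j+1})-w(x_j)=O(Q^{-2})$. Every integer $l\equiv\pm q'\pmod Q$ satisfies $|l|\ge q'$. Expanding $g$ in a Fourier series, we therefore get
$$
\Big|\sum_{j<Q}w(x_j)g(x_j)\Big|\le\frac{CQ}{q'}\sum_{|l|\ge q'}|\hat g(l)|+\frac{Q\|g\|_\infty}{(q')^{2}}\to0 .
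$$
So \eqref{w} holds. By Lemma \ref{Lstep}.ii, for large $a_{2k}$ there is a set $K_{k+1}\subset K_k$ that is elliptic for $(\beta_{2k+1},v_{k+1})$ and satisfies $|K_k\setminus K_{k+1}|\le5\sqrt{\eta_k}$.

\emph{Passage to the limit.} We have $|w(\theta+h)-w(\theta)|\le C'\min\{h,1/q'\}$, with $C'$ independent of $a_{2k}$. By the assumptions on $\omega$, for large $a_{2k}$ we also have
$$
|w(\theta+h)-w(\theta)|\le2^{-k}\omega(h)\ \text{ for all } h>0,\qquad
\|w\|_\infty\le2^{-k}\min\{1,r_1,\dots,r_{k-1}\}.
$$
Fix $a_{2k}$ with all these properties and continue the construction.

The uniform limit $v$ of the $v_k$ satisfies $|v(\theta+h)-v(\theta)|\le\omega(h)$. By \eqref{rk}, $|S_-^v(\beta_{2k})|\le1/k$. Finally, $|K_k|\ge1$ for all $k$, and Lemma \ref{Lup} gives $|\cZ|\ge1$.
\end{proof}

\section{Known properties of Schr\"odinger operators}\label{S6}

In ii)--v) the function $v$ is continuous and $\alpha$ is irrational.

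\medskip

i) (Floquet theory, see \cite[Chapter 7]{T00}.) \emph{For $\beta=p/q$ one has}
$$
\det(E-H_{\beta,\theta}(k))=D_\beta(E,\theta)-2\cos k .
$$
\emph{The bands have disjoint interiors. Two bands can touch only at a multiple eigenvalue of $H_{\beta,\theta}(0)$ or $H_{\beta,\theta}(\pi)$.}

\medskip

ii) (Thouless formula, see \cite{AS83,T00}.) \emph{Let $d\mathcal N$ be the average over $\theta$ of the spectral measures of $H_{\alpha,\theta}$ at $\delta_0$. Then}
$$
L(E)=\int\log|E-x|\,d\mathcal N(x).
$$
\emph{For an operator of period $q$, let $d\mathcal N$ be the average of the spectral measures at $\delta_1,\dots,\delta_q$. Then the same integral equals $1/q$ times the logarithm of the spectral radius of the monodromy matrix.}

\medskip

iii) (Kotani theory, see \cite{D07,S83}.) \emph{For $\im z>0$ let $u\ne0$ be a solution of $H_{\alpha,\theta}u=zu$ that is square summable at $+\infty$, and put $m(z,\theta)=-u(1)/u(0)$. For almost every $(E,\theta)\in\cZ\times\T$ the boundary value $m(E,\theta)=m(E+i0,\theta)$ exists, has positive imaginary part, and satisfies}
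$$
\im\langle(H_{\alpha,\theta}-E-i0)^{-1}\delta_0,\delta_0\rangle=\frac1{2\im m(E,\theta)} .
$$

iv) (Furman \cite{F97}.) \emph{For every $E$,}
$$
\lim_{m\to\infty}\,\sup_{\theta\in\T}\frac1m\log\|A_m^\alpha(E,\theta)\|=L(E).
$$

v) (Johnson \cite{J86}.) \emph{An energy $E$ belongs to $\Sigma$ if and only if $H_{\alpha,\theta}u=Eu$ has a non-zero bounded solution for some $\theta$.}

\end{document}
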